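\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

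\begin{document}

\title{Abelian varieties that cannot be built from curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the extent to which the motive and the derived category of a complex abelian variety can be obtained from curves. Grothendieck asked whether every variety is dominated by a product of curves. Serre found a counterexample, and Deligne \cite{Del} and Schoen \cite{Sch} gave obstructions in terms of rational Hodge theory. These obstructions vanish for abelian varieties, which are all dominated by products of curves. With rational coefficients, curves and abelian varieties therefore generate the same tensor category of motives. We are interested in the integral form of this statement:

\medskip
\noindent
{\em Is the integral motive of every abelian variety a direct summand of a sum of Tate twists of motives of products of symmetric powers of curves?}
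\medskip

The question has a categorical counterpart. Bondal asked whether the derived category of every smooth projective variety embeds in the derived category of a Fano manifold, which is then called a Fano host (see \cite{KL}). Hosts are known for complete intersections (Kiem--Kim--Lee--Lee \cite{KKLL}), for curves (Bondal--Orlov \cite{BO}, Narasimhan \cite{Nar}, Fonarev--Kuznetsov \cite{FK}) and for many K3 surfaces (Aravena \cite{Ar}). Lee and Moon \cite{LM} used moduli spaces of bundles on curves to produce hosts for all Jacobians, and hence for all principally polarized abelian varieties of dimension at most three. Since any abelian variety is an isogeny factor of a Jacobian, one may hope that some construction with curves will produce a host in general.

We show that the answer to the motivic question is negative and that the hope for the categorical one is unfounded, starting exactly in dimension four. Say that a smooth projective variety is \emph{built from curves} if its class in the completed Grothendieck ring of varieties lies in the closed subring generated by $\LL^{\pm1}$ and the symmetric powers of all smooth projective curves. This class of varieties is closed under products, projective bundles, and blow-ups with centres in the class. It contains all Jacobians and all moduli spaces of stable bundles of coprime rank and degree on curves. It also contains Thaddeus's spaces of stable pairs and the Fano moduli spaces of rank two bundles with fixed determinant of odd degree.

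\medskip
\noindent
{\bfseries Theorem.} {\em Let $Z$ be a very general principally polarized abelian variety of dimension at least four, or a very general cubic threefold. Let $X$ be any smooth projective variety built from curves. Then:
\begin{itemize}
\item[(i)] there is no fully faithful exact $\C$-linear functor $D^b(Z)\to D^b(X)$;
\item[(ii)] the integral Chow motive of $Z$ is not a direct summand of a finite sum of Tate twists of the motive of $X$;
\item[(iii)] $Z$ is not itself built from curves.
\end{itemize}}

Theorem~\ref{theo:main} is more precise. For abelian varieties of dimension $g$ there is an obstruction at every prime $p\le g/2$, so inverting a fixed finite set of primes does not restore the motivic statement. The obstruction also survives if K3 surfaces and their Hilbert schemes are admitted as building blocks, and for $g\geq6$ Prym varieties may be admitted as well. We do not decide whether an abelian variety has a Fano host of some other kind.

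The closest earlier results concern direct factors of Jacobians. By Beckmann and de Gaay Fortman \cite{BdGF} and Voisin \cite{Vo}, a principally polarized abelian variety $A$ is a direct factor of a product of Jacobians exactly when its minimal class is algebraic; see \cite{SS} for other ground fields. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that this fails for very general $A$ of dimension at least four, and Engel and Schreieder \cite{ES} treated odd primes. We use these theorems as input.

They say that $H^1(A,\Z)$ does not split off the \emph{first} cohomology of a product of Jacobians $B$. A correspondence or a Fourier--Mukai functor, however, can send $H^1(A,\Z)$ to cohomology of any odd degree. The groups $H^k(B,\Q)$ contain many more copies of $H^1(A,\Q)$, and their position with respect to the integral lattice is hard to describe. Our main technical result shows that they give no new splittings.

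\medskip
\noindent
{\bfseries Theorem \ref{theo:factor}.} {\em Let $A$ be a principally polarized abelian variety with Hodge group $\Sp_{2g}$, and let $B$ be any abelian variety. Suppose that multiplication by an integer $n$ on $H^1(A,\Z)$ factors through $H^*(B,\Z)$ by morphisms of Hodge structures, Tate twists being allowed. Then multiplication by $n^2$ on $A$ factors through a power of $B$.}
\medskip

Section~\ref{sec:defs} introduces the invariants we use and illustrates them on an example. Section~\ref{sec:main} contains the precise statements. In section~\ref{sec:abelian} we prove Theorem~\ref{theo:factor}, and in section~\ref{sec:sym} we pass from abelian varieties to symmetric powers of curves. The main theorems are proved in section~\ref{sec:ring}. In section~\ref{sec:moduli} we check that the moduli spaces listed above are built from curves. Two facts about topological $K$-theory are proved in the appendix.

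\section{Some definitions}\label{sec:defs}

All varieties are defined over $\C$, and curves are smooth, projective and connected. On a finite direct sum of polarizable rational Hodge structures, let $\delta$ be the operator which acts on the $(a,b)$-component of the complexification by $a-b$. A $\Q$-linear map between two such sums is a \emph{Hodge map} if it commutes with $\delta$. Algebraic correspondences of any degree induce Hodge maps.

The \emph{Hodge group} is the smallest algebraic $\Q$-group containing the circle $\exp(i\mathbb R\delta)$. It is connected and reductive, and Hodge maps are equivariant for it. We call a principally polarized abelian variety $A$ of dimension $g$ \emph{Hodge generic} if the Hodge group of $H^1(A,\Q)$ is $\Sp_{2g}$. For such an $A$ we write
\[
H=H^1(A,\Z),\qquad V=H^1(A,\Q).
\]
Every Hodge map $H\to H$ is multiplication by an integer.

To a smooth projective variety $X$ and an odd integer $j$ we attach two lattices:
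\[
H_{[j]}(X)=\operatorname{im}\bigl(H^j(X,\Z)\to H^j(X,\Q)\bigr),\qquad
K_{[j]}(X)=\ch\bigl(K^1(X)\bigr)\cap H^{\ge j}(X,\Q).
\]
Here $K^1$ is topological $K$-theory. The second lattice spans the odd cohomology in degrees at least $j$, and it equals $\ch(K^1(X))$ for all $j\le1$.

\begin{defi}\label{def:r}
Fix a Hodge generic $A$ and a prime $p$. Let $L$ be a full lattice in a sum of polarizable rational Hodge structures. We denote by $r(L)$ the rank of the reduction modulo $p$ of the composition pairing on Hodge maps,
\[
\Hom_{\rm Hdg}(H,L)\times\Hom_{\rm Hdg}(L,H)\longrightarrow\Z .
\]
A smooth projective variety $X$ \emph{avoids $A$ at $p$} if $r(H_{[j]}(X))=r(K_{[j]}(X))=0$ for all odd $j$.
\end{defi}

Clearly $r(H)=1$ and $r(L\oplus L')=r(L)+r(L')$. If an integer prime to $p$, acting on $L$, factors through $L'$ by Hodge maps, then $r(L)\le r(L')$.

Next we describe the building blocks. For an abelian variety $B$, the integers $m$ such that multiplication by $m$ on $A$ factors through a power of $B$ form an ideal. Let $d(A,B)\ge0$ be its generator. Equivalently, $d(A,B)$ generates the ideal spanned by all composites of Hodge maps $H\to H^1(B,\Z)\to H$.

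\begin{defi}
An abelian variety is \emph{$p$-split} if multiplication by some integer prime to $p$ factors through a product of Jacobians.

A smooth projective variety $Y$ is \emph{of K3 type} if $H^*(Y,\Q)$ is obtained, by sums, tensor products, Tate twists and direct summands, from effective polarizable Hodge structures of weight two with $h^{2,0}\le1$.
\end{defi}

Both classes are closed under products. Jacobians are $p$-split for all $p$, and Prym varieties of double covers are $p$-split for odd $p$. K3 surfaces, their Hilbert schemes of points, cubic fourfolds, and all varieties with $h^{a,b}=0$ for $a\ne b$ are of K3 type.

Let $\widehat K$ be the completion of $K_0(\Var)[\LL^{-1}]$ with respect to the subgroups $F^m$ spanned by the classes $[S]\LL^{-i}$ with $\dim S-i\le -m$.

\begin{defi}
Let $\cR\subset\widehat K$ be the closure of the subring generated by $\LL^{\pm1}$ and the classes $[\Sym^kC]$, for all curves $C$ and all $k$. Let $\cR_p\supset\cR$ be the closed subring obtained by adjoining the classes of all $p$-split abelian varieties and all varieties of K3 type.
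\end{defi}

Thus $X$ is built from curves when $[X]\in\cR$.

\begin{ex}
Let $A'$ be an abelian variety of dimension $g$ with $\Hom(A,A')=0$. Let $B$ be the quotient of $A\times A'$ by the graph of an isomorphism $A[p]\cong A'[p]$. Then $\Hom(A,B)$ is generated by the inclusion, and $\Hom(B,A)$ is generated by the projection $B\to A/A[p]\cong A$. Their composite is $p$, so $d(A,B)=p$ and $r(H^1(B,\Z))=0$.

The rational motives of $B$ and $A\times A'$ are isomorphic, so the rational motive of $A$ is a summand of that of $B$. Nevertheless Theorem~\ref{theo:factor} will show that $r(H^k(B,\Z))=0$ in every degree, so that $B$ avoids $A$ at $p$.
\end{ex}

\section{Main results}\label{sec:main}

Let $\gamma_A=\theta^{g-1}/(g-1)!\in H_2(A,\Z)$ be the minimal class of a principally polarized abelian variety $(A,\theta)$. We rely on the following three results.

\begin{itemize}
\item Every integral Hodge class in $H_2$ of a product of Jacobians is algebraic \cite[Theorem 1.2]{BdGF}.
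\item If $A$ is very general of dimension at least $4$, or is the intermediate Jacobian of a very general cubic threefold, then no odd multiple of $\gamma_A$ is algebraic \cite[Theorems 1.1 and 1.3]{EGS}.
\item If $A$ is very general of dimension $g$ and $m\gamma_A$ is algebraic, then $m$ is divisible by every prime $p\le g/2$ \cite[Theorem 1.1, for one-cycles]{ES}.
\end{itemize}

Our first result is a criterion. The equivalence of (a) and (b) is the $p$-local form of the theorem of \cite{BdGF,Vo} quoted in the introduction. The new implication is from (c) to (b).

\begin{theo}\label{theo:criterion}
For a Hodge generic principally polarized abelian variety $A$ and a prime $p$, the following are equivalent.
\begin{itemize}
\item[(a)] The class $m\gamma_A$ is algebraic for some $m$ prime to $p$.
\item[(b)] $A$ is $p$-split.
\item[(c)] The Chow motive of $A$ with $\Z_{(p)}$-coefficients is a direct summand of a finite sum of Tate twists of the motive of a smooth projective variety built from curves.
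\end{itemize}
If these conditions fail, then every smooth projective $X$ with $[X]\in\cR_p$ avoids $A$ at $p$.
\end{theo}

\begin{theo}\label{theo:main}
Let the smooth projective variety $Z$ and the prime $p$ be as in one of the following cases:
\begin{itemize}
\item the Albanese variety of $Z$ is a very general principally polarized abelian variety of dimension $g\geq4$, and $p\le g/2$;
\item $Z$ is a very general cubic threefold, and $p=2$.
\end{itemize}
Let $X$ be a smooth projective variety with $[X]\in\cR_p$. Then:
\begin{itemize}
\item[(i)] there is no fully faithful exact $\C$-linear functor $D^b(Z)\to D^b(X)$;
\item[(ii)] the Chow motive of $Z$ with $\Z_{(p)}$-coefficients is not a direct summand of a finite sum of Tate twists of the motive of $X$;
\item[(iii)] $[Z]\notin\cR_p$.
\end{itemize}
\end{theo}

The theorem of the introduction follows by taking $p=2$.

\section{Abelian varieties}\label{sec:abelian}

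Throughout this section $A$ is Hodge generic of dimension $g$, and $\fs=\mathfrak{sp}(V)$.

\subsection{The rational structure}

Let $T$ be a sum of polarizable rational Hodge structures, and let $\fg$ be the Lie algebra of the Hodge group of $V\oplus T$. It is reductive and surjects onto the simple algebra $\fs$. Hence $\fg=\fs\oplus\fg'$ canonically, where $\fg'$ is the kernel. In this way $\fs$ acts on $T$. The action does not change when $T$ is enlarged by further summands, so it commutes with Hodge maps and is compatible with tensor products.

Write $\delta=\delta_\fs+\delta'$ accordingly. The two summands commute and are semisimple. The element $\delta_\fs$ has eigenvalues $\pm1$ on $V_\C$. On the irreducible $\fs_\C$-module $U_\lambda$ of highest weight $\lambda=(\lambda_1\ge\dots\ge\lambda_g\ge0)$ its extreme eigenvalues are therefore $\pm|\lambda|$, where $|\lambda|=\sum\lambda_i$. The next lemma is a standard weight computation, of the kind used in \cite{Del,Sch,MZ}.

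\begin{lemma}\label{lem:weights}
\begin{itemize}
\item[(1)] For an abelian variety $B$ there is an isomorphism of $\fs$-modules
\[
H^1(B,\Q)\cong (V\otimes M)\oplus W,
\]
with trivial action on $M$ and $W$. Every $\fs$-linear map between $V$ and $H^1(B,\Q)$, in either direction, is a Hodge map.
\item[(2)] If $g\ge3$ and $Y$ is of K3 type, then $\fs$ acts trivially on $H^*(Y,\Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $U_\lambda$, with $\lambda\ne0$, occurs in $T_\C$. If $c$ is an eigenvalue of $\delta'$ on its multiplicity space, then both $c+|\lambda|$ and $c-|\lambda|$ are eigenvalues of $\delta$.

For $T=H^1(B,\Q)$ these numbers lie in $\{\pm1\}$, so $|\lambda|=1$ and $c=0$. Thus $U_\lambda=V_\C$, and $\delta'$ vanishes on the corresponding isotypic component. Since $V$ is absolutely irreducible, the decomposition in (1) exists over $\Q$, and $\delta$ acts on $V\otimes M$ as $\delta\otimes1$. This proves (1).

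For (2) it is enough to treat an effective $T$ of weight two with $h^{2,0}\le1$. The eigenvalues of $\delta$ are among $0,\pm2$, and $\pm2$ have multiplicity at most one. Hence $|\lambda|\le2$, and one of the two extreme eigenspaces of $\delta_\fs$ on $U_\lambda$ is a line. These eigenspaces contain the weight spaces of all permutations of $\lambda$ and of $-\lambda$ respectively. So all the $\lambda_i$ are equal, and $|\lambda|\ge g\ge3$. This is a contradiction.
\end{proof}

\subsection{The integral structure}

The following statement is pure linear algebra. The lattice $\Lambda$ in it is arbitrary. It need not be preserved by $\fs\cap\End(H)$, nor be compatible with the direct sum decomposition.

\begin{prop}\label{prop:lattice}
Let $H$ be a lattice with a unimodular symplectic form, and put $V=H_\Q$ and $\fs=\mathfrak{sp}(V)$. Let $\Lambda$ be a full lattice in the $\fs$-module $(V\otimes M)\oplus W$, where $M$ and $W$ are trivial modules of finite dimension. Let $d\ge0$ generate the ideal spanned by all composites of $\fs$-linear maps $H\to\Lambda\to H$. Suppose that
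\[
u:H\to\textstyle\bigwedge^k\Lambda,\qquad v:\bigwedge^k\Lambda\to H
\]
are $\fs$-linear and that $vu=n$. Then $d$ divides $n^2$.
\end{prop}

Here a map of lattices is called $\fs$-linear if its rational extension is.

\begin{proof}
If $M=0$ then $u=0$ and there is nothing to prove. Assume $M\ne0$, so that $d>0$. We regard elements of $\End(V)\otimes\End(M)$ as endomorphisms of $\Lambda_\Q$ which vanish on $W$. In particular $\xi\in\fs$ acts on $\Lambda_\Q$ as $\xi\otimes1$.

\begin{claim}
There is an $\alpha\in\End(M)$ with $\tr\alpha=n$ such that $\xi\otimes\alpha$ preserves $\Lambda$ for every $\xi\in\fs\cap\End(H)$.
\end{claim}

For $P\in\End(\Lambda_\Q)$, let $D_P$ be the derivation of the exterior algebra which extends $P$. Define
\[
\psi:\End(\Lambda_\Q)\to\End(V),\qquad \psi(P)=v\circ D_P\circ u .
\]
This map is $\fs$-linear and sends $\End(\Lambda)$ into $\End(H)$. Since $u$ and $v$ are $\fs$-linear,
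\begin{equation}\label{eq:psi}
\psi(\eta\otimes1)=n\eta\qquad\text{for all }\eta\in\fs .
\end{equation}
Let $\psi^t:\End(V)\to\End(\Lambda_\Q)$ be the transpose of $\psi$ for the trace forms:
\[
\tr\bigl(\psi^t(Q)P\bigr)=\tr\bigl(Q\,\psi(P)\bigr).
\]
It is again $\fs$-linear. It sends $\End(H)$ into $\End(\Lambda)$, because the trace form on $\End(\Lambda)$ is unimodular.

The $\fs$-module $\End(\Lambda_\Q)$ is the sum of $\End(V)\otimes\End(M)$, copies of $V$, and trivial modules. The adjoint module $\fs\cong\Sym^2V$ is absolutely irreducible, is neither $V$ nor trivial, and occurs exactly once in $\End(V)\cong\Sym^2V\oplus\bigwedge^2V$. Hence there is an $\alpha\in\End(M)$ with
\[
\psi^t(\xi)=\xi\otimes\alpha\qquad\text{for all }\xi\in\fs .
\]
For $\xi,\eta\in\fs$, equation \eqref{eq:psi} gives
\[
\tr(\xi\eta)\,\tr\alpha=\tr\bigl(\psi^t(\xi)(\eta\otimes1)\bigr)=n\tr(\xi\eta).
\]
The trace form on $\fs$ is not zero, so $\tr\alpha=n$. The claim follows.

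\begin{claim}
The operator $Q\otimes\alpha^2$ preserves $\Lambda$ for every $Q\in\End(H)$.
\end{claim}

Since $(\xi\otimes\alpha)(\eta\otimes\alpha)=\xi\eta\otimes\alpha^2$, it suffices to show that products of two elements of $\fs\cap\End(H)$ span $\End(H)$ over $\Z$. For $y,z\in H$ put $e_{y,z}(x)=\langle z,x\rangle y$. Then $e_{y,y}\in\fs\cap\End(H)$, and
\[
e_{y,y}\,e_{z,z}=\langle y,z\rangle\,e_{y,z}.
\]
If $y$ is primitive, the vectors $z$ with $\langle y,z\rangle=1$ generate $H$. So the span of the products contains $e_{y,z}$ for all primitive $y$ and all $z$. By unimodularity these elements span $\End(H)$, which proves the claim.

\medskip

Now let $\pi:\Lambda_\Q\to V\otimes M$ be the projection, and consider two full lattices in $M$:
\[
M'=\{m\in M: H\otimes m\subset\Lambda\},\qquad
M''=\sum_{\varphi\in H^\vee}(\varphi\otimes1)(\pi\Lambda).
\]
The $\fs$-linear maps $H\to\Lambda$ are the maps $y\mapsto y\otimes m$ with $m\in M'$. The $\fs$-linear maps $\Lambda\to H$ are the maps $(1\otimes\ell)\pi$ with $\ell\in\Hom(M'',\Z)$. Their composite is the integer $\ell(m)$. By the definition of $d$ we get $M'\subset dM''$.

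Take $\varphi\in H^\vee$ and $x\in\Lambda$, and put $m=(\varphi\otimes1)(\pi x)$. For $y\in H$, apply the second claim to $Q=\varphi(\cdot)\,y$. This gives
\[
y\otimes\alpha^2m=(Q\otimes\alpha^2)(x)\in\Lambda ,
\]
so $\alpha^2m\in M'$. We conclude that
\[
\alpha^2M''\subset M'\subset dM''.
\]
Thus $\alpha^2/d$ preserves a lattice, and the eigenvalues of $\alpha/\sqrt d$ are algebraic integers. So is their sum $n/\sqrt d$. Therefore $n^2/d\in\Z$.
\end{proof}

\begin{theo}\label{theo:factor}
Let $A$ be a Hodge generic principally polarized abelian variety and let $B$ be any abelian variety. If a composite of Hodge maps $H\to H^*(B,\Z)\to H$ equals $n$, then $d(A,B)$ divides $n^2$.
\end{theo}

\begin{proof}
Put $\Lambda=H^1(B,\Z)$, so that $H^k(B,\Z)=\bigwedge^k\Lambda$. By Lemma~\ref{lem:weights}(1), Proposition~\ref{prop:lattice} applies with $d=d(A,B)$. Write $n=\sum n_k$, where $n_k$ is the composite through $H^k(B,\Z)$. Then $d\mid n_k^2$ for each $k$. The integers whose square is divisible by $d$ form an ideal, so $d\mid n^2$.
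\end{proof}

\begin{rem}
Some hypothesis on the Hodge group is needed. Let $B$ be a simple abelian threefold with an action of an imaginary quadratic field $F$ of signature $(2,1)$. Then $\bigwedge^3_FH^1(B,\Q)\subset H^3(B,\Q)$ is a Tate twist of $H^1(E,\Q)$ for an elliptic curve $E$ with complex multiplication by $F$ (see \cite{MZ}). Yet $\Hom(E,B)=0$.
\end{rem}

\begin{cor}\label{cor:BY}
Suppose that $A$ is not $p$-split. If $B$ is a $p$-split abelian variety and $Y$ is of K3 type, then $B\times Y$ avoids $A$ at $p$.
\end{cor}

\begin{proof}
Principally polarized abelian varieties of dimension at most three are products of Jacobians, so $g\ge4$. By Lemma~\ref{lem:weights}(2), $\fs$ acts trivially on $H^*(Y,\Q)$. Moreover $p$ divides $d(A,B)$. Otherwise an integer prime to $p$, acting on $A$, would factor through a power of $B$, and a further such multiple would factor through a product of Jacobians.

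Since $B$ is a real torus, the Chern character identifies $K^*(B)$ with the free group $H^*(B,\Z)$. The rational cohomology of $Y$ lies in even degrees, so the K\"unneth formula gives
\[
\ch K^1(B\times Y)=H^{\rm odd}(B,\Z)\otimes\ch K^0(Y).
\]
Choose a basis of $\ch K^0(Y)$ adapted to its filtration by the saturated sublattices $\ch K^0(Y)\cap H^{\ge i}(Y,\Q)$. This exhibits each $K_{[j]}(B\times Y)$, $\fs$-linearly, as a direct sum of lattices $H^k(B,\Z)$. The K\"unneth formula in cohomology does the same for $H_{[j]}(B\times Y)$.

Hodge maps are $\fs$-linear. So any composite of Hodge maps from $H$ to itself through one of these lattices is a sum of integers $n$ as in Proposition~\ref{prop:lattice}. Each of them is divisible by $p$, because $p\mid d(A,B)\mid n^2$.
\end{proof}

\section{Symmetric powers of curves}\label{sec:sym}

High symmetric powers of a curve are projective bundles over its Jacobian. The low ones are handled by Dold's splitting argument \cite{Dold}, which we recall in the form we need. A correspondence is called \emph{integral} if it is an algebraic cycle with integer coefficients.

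\begin{lemma}\label{lem:dold}
Let $x_0$ be a point of a curve $C$, and let $\iota:\Sym^kC\to\Sym^{k+1}C$ be addition of $x_0$. Then $\iota^*$ has a right inverse on rational cohomology, induced by an integral correspondence of degree zero.
\end{lemma}

\begin{proof}
For $0\le m\le l$ let $a:\Sym^mC\times\Sym^{l-m}C\to\Sym^lC$ be the addition map, and put $\tau_{l,m}=a_*\pr_1^*$. This is induced by an integral correspondence of degree zero. Put $\tau_{l,-1}=0$.

Identify $H^*(\Sym^lC,\Q)$ with the symmetric part of $H^*(C^l,\Q)$. Then $\tau_{l,m}(x)=\sum_I\pr_I^*x$, where $I$ runs over the subsets of $\{1,\dots,l\}$ with $m$ elements, and $\iota^*$ is the restriction which sets the last coordinate equal to $x_0$. Separating the subsets that contain the last index, we find
\[
\iota^*\tau_{l+1,m}=\tau_{l,m}+\tau_{l,m-1}\,\iota^*\qquad(0\le m\le l).
\]
Put $s=\sum_{i=0}^k(-1)^i\,\tau_{k+1,k-i}\,(\iota^*)^i$. Then $\iota^*s$ is a telescoping sum, equal to $\tau_{k,k}=\mathrm{id}$.
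\end{proof}

\begin{prop}\label{prop:blocks}
Suppose that $A$ is Hodge generic and not $p$-split. Let
\[
X=\Sym^{k_1}C_1\times\dots\times\Sym^{k_s}C_s\times B\times Y,
\]
where the $C_i$ are curves, $B$ is $p$-split and $Y$ is of K3 type. Then $X$ avoids $A$ at $p$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:dold} and Lemma~\ref{lem:retract} of the appendix, the numbers $r(H_{[j]}(X))$ and $r(K_{[j]}(X))$ do not decrease when one of the $k_i$ is increased. We may therefore assume that all $k_i$ are large.

Each $\Sym^{k_i}C_i$ is then the projectivization of a vector bundle on $\Jac C_i$. So $X$ is an iterated projective bundle over $B'\times Y$, where $B'=B\times\prod\Jac C_i$ is $p$-split. The assertion follows from Corollary~\ref{cor:BY} and Lemma~\ref{lem:blowup}(1).
\end{proof}

\section{The comparison in the Grothendieck ring}\label{sec:ring}

We now assemble the numbers $r$ into additive invariants of varieties. Integral Hodge structures were used for a similar purpose by Efimov \cite{Ef}, and the passage to the completion follows Ekedahl \cite{Ek}. For $X$ smooth and projective put
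\[
\chi^H(X)=\sum_{j\text{ odd}}r\bigl(H_{[j]}(X)\bigr)t^j,\qquad
\chi^K(X)=\sum_{j\text{ odd}}r\bigl(K_{[j]}(X)\bigr)t^j .
\]
Both are elements of $\Z((t^{-1}))$ of degree at most $2\dim X$. They both vanish if and only if $X$ avoids $A$ at $p$.

\begin{prop}\label{prop:measure}
Each of $\chi^H$ and $\chi^K$ extends to a continuous additive map $\chi:\widehat K\to\Z((t^{-1}))$ with $\chi(\LL x)=t^2\chi(x)$.
\end{prop}

\begin{proof}
By Bittner's theorem \cite{Bit}, the group $K_0(\Var)$ is generated by the classes of smooth projective varieties, subject to $[\emptyset]=0$ and the relations
\[
[\widetilde X]-[E]=[X]-[S].
\]
Here $\widetilde X$ is the blow-up of $X$ along a smooth centre $S$, and $E$ is the exceptional divisor. If $S$ has codimension $c\geq1$, Lemma~\ref{lem:blowup} gives
\[
\chi(E)=\sum_{i=0}^{c-1}t^{2i}\chi(S),\qquad
\chi(\widetilde X)=\chi(X)+\sum_{i=1}^{c-1}t^{2i}\chi(S).
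\]
Also $\chi$ is additive on disjoint unions. So $\chi$ is defined on $K_0(\Var)$.

From $\chi(X\times\PP^1)=(1+t^2)\chi(X)$ we get $\chi(\LL x)=t^2\chi(x)$, so $\chi$ extends to $K_0(\Var)[\LL^{-1}]$. By resolution of singularities, the class of a variety of dimension $e$ is an integer combination of classes of smooth projective varieties of dimension at most $e$. Hence $\chi$ sends $F^m$ to series of degree at most $-2m$, and it extends continuously to $\widehat K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
We first recall why (a) and (b) are equivalent. Suppose that $m\gamma_A=\sum\epsilon_if_{i*}[C_i]$ with $\epsilon_i=\pm1$, where $f_i:\Jac C_i\to A$ are homomorphisms. Using the principal polarizations to form duals, this identity reads $\sum\epsilon_if_if_i^\vee=m$. So (a) implies (b). Conversely, let $A\xrightarrow{f}J\xrightarrow{h}A$ be multiplication by $m$, with $J$ a product of Jacobians. The class $f_*\gamma_A$ is algebraic by \cite{BdGF}, and hence so is $h_*f_*\gamma_A=m^2\gamma_A$.

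Assume (b), with $m$ prime to $p$ and $J$ as above. The correspondence $[m]^*$ factors through the motive of $J$, and $[m]_*[m]^*=m^{2g}$ is a unit in $\Z_{(p)}$. So the motive of $A$ is a summand of that of $J$, which is a summand of the motive of a product of high symmetric powers of curves. This gives (c).

Now suppose that (b) fails. The subgroup of $\cR_p$ spanned by the elements $\LL^i[X]$, with $X$ as in Proposition~\ref{prop:blocks}, is a dense subring. By that proposition and Proposition~\ref{prop:measure}, both $\chi^H$ and $\chi^K$ vanish on $\cR_p$. This is the last assertion of the theorem.

Finally, if (c) held for a variety $X$, then an integer prime to $p$, acting on $H$, would factor by Hodge maps through a finite sum of lattices $H_{[j]}(X)$. One of these would have $r\ge1$, although $[X]\in\cR\subset\cR_p$. So (c) fails when (b) does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
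Let $A$ be the Albanese variety of $Z$ in the first case and its intermediate Jacobian in the second. In both cases $A$ is a very general member of a family whose monodromy is Zariski dense in the symplectic group; for cubic threefolds see \cite{Bea}. Hence $A$ is Hodge generic \cite{Del}. By the results of \cite{EGS,ES} recalled in section~\ref{sec:main}, condition (a) of Theorem~\ref{theo:criterion} fails. Therefore $X$ avoids $A$ at $p$.

We next check that $H$ is a retract, by Hodge maps, of one of the lattices $H_{[j]}(Z)$ and also of $K_{[1]}(Z)=\ch K^1(Z)$. In the first case $H=H^1(Z,\Z)$. Viewing a class in $H^1(Z,\Z)$ as a map $Z\to U(1)$ shows that it lies in $\ch K^1(Z)$. The degree one component of the Chern character of a map $Z\to U(N)$ is the integral class given by its determinant, and this provides the retraction. In the second case the cohomology of $Z$ is torsion free and its odd part is $H^3(Z,\Z)$. So $\ch K^1(Z)=H^3(Z,\Z)$, which is $H$ up to a Tate twist.

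In particular $Z$ does not avoid $A$ at $p$, which proves (iii). If the motive of $Z$ were a summand as in (ii), some $r(H_{[j]}(X))$ would be positive. This proves (ii).

For (i), let $\Phi:D^b(Z)\to D^b(X)$ be fully faithful. By Orlov's theorem \cite{Or2}, a fully faithful exact functor between such categories is given by a kernel, which is unique up to isomorphism. The right adjoint of $\Phi$ is then also given by a kernel, and the convolution of the two kernels is the structure sheaf of the diagonal of $Z$. The two kernels act on topological $K$-theory, and under the Chern character they act by Hodge maps. So $K_{[1]}(Z)$ is a retract of $K_{[1]}(X)$, and $r(K_{[1]}(X))\ge1$. This is a contradiction.
\end{proof}

\begin{rem}
Exceptional objects contribute nothing to $K^1$. The same proof therefore excludes fully faithful functors of Fourier--Mukai type from the Kuznetsov component $\langle\mathcal O,\mathcal O(1)\rangle^\perp$ of a very general cubic threefold to $D^b(X)$.
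\end{rem}

\section{Moduli spaces of bundles}\label{sec:moduli}

It remains to justify the examples given in the introduction. Closure under products, projective bundles and blow-ups is clear from the definition of $\cR$. The classes $\LL-1$ and $[\PP^n]$ are invertible in $\cR$, since they are monic polynomials in $\LL$. So the base of a projective bundle is built from curves whenever the total space is. This applies to $\Sym^kC\to\Jac C$ for large $k$.

Let $C$ be a curve of genus $g_C\ge2$, and fix a line bundle on it of large odd degree. Thaddeus \cite{Th} constructs smooth projective moduli spaces of stable pairs of rank two with this determinant. The first is a projective space. Consecutive ones have a common blow-up, whose centres are projective bundles over symmetric powers of $C$. The last is a projective bundle over the moduli space of stable bundles of rank two with the given determinant. Hence all these spaces are built from curves.

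For arbitrary rank $n$, put $\zeta_C(x)=\sum_k[\Sym^kC]x^k$. The formula of Behrend and Dhillon \cite{BD}, in the form given in \cite[\S4]{HPL}, says that the stack of bundles of rank $n$ and degree $e$ has class
\[
[\Bun_{n,e}]=\LL^{(n^2-1)(g_C-1)}\,\frac{[\Jac C]}{\LL-1}\,\prod_{i=2}^n\zeta_C(\LL^{-i})\ \in\ \cR .
\]
The class of each unstable Harder--Narasimhan stratum is a power of $\LL$ times a product of classes of stacks of semistable bundles of smaller rank. The dimensions of the strata tend to $-\infty$. By induction on $n$, the stack of semistable bundles has class in $\cR$. When $n$ and $e$ are coprime, the class of the moduli space is $\LL-1$ times the class of this stack, so the moduli space is built from curves.

\begin{cor}
The derived category of a very general principally polarized abelian variety of dimension at least four, or of a very general cubic threefold, does not embed in the derived category of any product of the varieties considered in this section, whatever the curves.
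\end{cor}

\section{Appendix}

We prove here the two properties of the lattices $H_{[j]}$ and $K_{[j]}$ that were used above. Both rest on the Riemann--Roch theorem in topological $K$-theory. If $\Gamma\subset X\times X'$ is a subvariety, then $[\mathcal O_\Gamma]$ induces a map $K^1(X)\to K^1(X')$. Under the Chern character this is a Hodge map, equal to the action of the cycle $\Gamma$ plus terms of strictly higher cohomological degree.

\begin{lemma}\label{lem:retract}
Let $u$ and $v$ be integral correspondences of degree zero from $X$ to $X'$ and from $X'$ to $X$, with $vu=\mathrm{id}$ on $H^*(X,\Q)$. Then $H_{[j]}(X)$ and $K_{[j]}(X)$ are retracts, by Hodge maps, of $H_{[j]}(X')$ and $K_{[j]}(X')$ respectively.
\end{lemma}

\begin{proof}
This is clear for $H_{[j]}$. For $K_{[j]}$, replace each component of $u$ and $v$ by its structure sheaf. We obtain Hodge maps $K_{[j]}(X)\to K_{[j]}(X')\to K_{[j]}(X)$ whose composite is the identity plus terms that raise the degree. The composite is a unipotent endomorphism of a lattice, hence an automorphism, and its inverse is again a Hodge map.
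\end{proof}

\begin{lemma}\label{lem:blowup}
Let $L_{[j]}$ stand for either $H_{[j]}$ or $K_{[j]}$. There are isomorphisms, given by Hodge maps, as follows.
\begin{itemize}
\item[(1)] If $E\to S$ is the projectivization of a vector bundle of rank $c$, then
\[
L_{[j]}(E)\cong\bigoplus_{i=0}^{c-1}L_{[j-2i]}(S).
\]
\item[(2)] If $\widetilde X$ is the blow-up of $X$ along a smooth centre $S$ of codimension $c$, then
\[
L_{[j]}(\widetilde X)\cong L_{[j]}(X)\oplus\bigoplus_{i=1}^{c-1}L_{[j-2i]}(S).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $H_{[j]}$ these are the usual formulas in integral cohomology.

For $K_{[j]}$, write $q:E\to S$ for the projection and put $\omega=[\mathcal O_E(1)]-1$. In case (2), let $E$ be the exceptional divisor, $e:E\to\widetilde X$ its inclusion and $b:\widetilde X\to X$ the blow-down. Orlov's semiorthogonal decompositions \cite{Or1} give
\[
K^1(E)=\bigoplus_{i=0}^{c-1}\omega^i\,q^*K^1(S),\qquad
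K^1(\widetilde X)=b^*K^1(X)\oplus\bigoplus_{i=1}^{c-1}e_*\bigl(\omega^{i-1}q^*K^1(S)\bigr).
\]
Under the Chern character, the map defining the summand with index $i$ raises degrees by at least $2i$. Its leading term is the corresponding map in the cohomological formula. So these decompositions respect the degree filtrations, shifted by $2i$ on that summand, and they induce isomorphisms on the associated graded rational vector spaces. They are therefore isomorphisms of filtered vector spaces. Intersecting with the lattices $\ch K^1$ gives the result.
\end{proof}

\end{document}
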